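\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Locking and depinning of passive scalars in KPZ}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle advected by the stationary stochastic Burgers flow is exactly solvable for one choice of its parameters, where it is a time-reversed directed polymer. We study the particle away from that point. For a family of singular diffusions with molecular diffusivity $\kappa\in[0,1]$, subject to an arbitrary adapted force below an explicit threshold, we prove that the particle is locked to the competition interface of the flow. The force produces no drift, the displacement is of order $t^{2/3}$, and its limit is the Pr\"ahofer--Spohn law. For $\kappa=0$ the threshold is sharp, and we find the velocity for every constant force. We prove the same locking for passive sliders on the single-step growth model, for an explicit open set of rates, which confirms in this range a prediction of Drossel and Kardar. The proofs rest on a supermartingale built from an independent copy of the invariant measure.
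\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $Z$ solve the stochastic heat equation (SHE) on the line,
\begin{equation}\label{e.she}
\partial_tZ=\tfrac12\Delta Z+\beta Z\xi,\qquad Z(0,x)=e^{\beta W_0(x)}.
\end{equation}
Here $\beta>0$, $\xi$ is a spacetime white noise, and $W_0$ is an independent two-sided Brownian motion. With $h=\log Z$, the field $u=\nabla h$ is the stationary solution of the stochastic Burgers equation, and $-u$ is the velocity of the fluid. We consider a particle which is carried by the fluid and does not act on it:
\begin{equation}\label{e.sde}
dY_t=\Big(b_t-\frac{1+\kappa}{2}\,u(t,Y_t)\Big)dt+\sqrt\kappa\,dB_t,\qquad Y_0=0.
\end{equation}
The number $\kappa\in[0,1]$ is the molecular diffusivity and $B$ is a Brownian motion independent of the flow. The force $b$ is any bounded progressively measurable process, so it may depend on the whole past of the flow and of the particle. For $\kappa=1$ and $b=0$, \eqref{e.sde} is the passive scalar that Gu and Komorowski studied on the torus \cite[Section 4]{GK23}.

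Since $u$ is a distribution, \eqref{e.sde} needs an interpretation. We work with a filtration $(\F_t)$ for which $\xi$ is a white noise, $B$ is a Brownian motion and $W_0$ is $\F_0$-measurable. A continuous adapted process $Y$ with $Y_0=0$ is called a \emph{solution} if, for all $f\in C_c^\infty(\R)$,
\begin{equation}\label{e.weak}
\begin{aligned}
d\int_{-\infty}^{Y_t}fZ\,dy={}&\Big[\frac12\int_{-\infty}^{Y_t}f''Z\,dy+\Big(b_tf-\frac{1-\kappa}2f'\Big)(Y_t)\,Z(t,Y_t)\Big]dt\\
&+\sqrt\kappa\,f(Y_t)Z(t,Y_t)\,dB_t+\beta\int_{-\infty}^{Y_t}fZ\,\xi\,dy\,dt .
\end{aligned}
\end{equation}
For a mollified noise, \eqref{e.weak} is the It\^o formula for \eqref{e.sde}. For all the parameters considered below, the mollified diffusions are tight and every limit point is a solution, see Proposition~\ref{p.exist}. Our results hold for every solution, so uniqueness is not needed.

Let $Z^-$ and $Z^+$ solve the SHE with the same noise and with initial data $Z(0,x)1_{x<0}$ and $Z(0,x)1_{x>0}$. The \emph{competition interface} $\cX_t$ is the unique point where $Z^-(t,\cdot)=Z^+(t,\cdot)$. It depends on the flow only. Define
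\[
\mathfrak X=\operatorname*{argmax}_{y\in\R}\big(\mathcal A(y)-y^2+\sqrt2\,\mathcal B(y)\big),\qquad F_c=\frac{(1-\kappa)\beta^2}{4},
\]
where $\mathcal A$ is the Airy$_2$ process and $\mathcal B$ is an independent two-sided Brownian motion. The density of $\mathfrak X$ is the scaling function of Pr\"ahofer and Spohn \cite{PS04,Pim22}.

\begin{theorem}\label{t.lock}
Let $\kappa\in[0,1]$, and suppose that $|b_t|\le\alpha F_c$ for all $t$, where $\alpha\in(0,1)$. Then there is $C$ such that, for all large $t$,
\begin{equation}\label{e.lock}
\EE|Y_t-\cX_t|\le C\sqrt t\,\log t .
\end{equation}
Moreover, as $t\to\infty$,
\begin{equation}\label{e.limit}
\frac{Y_t}{2^{1/3}(\beta t)^{2/3}}\Rightarrow\mathfrak X,\qquad\quad \frac{\EE Y_t^2}{(\beta t)^{4/3}}\to2^{2/3}\,\E\,\mathfrak X^2 .
\end{equation}
\end{theorem}

Thus all such particles in the same flow follow the same trajectory on the scale $t^{2/3}$, whatever their diffusivities, forces and thermal noises. In particular, a constant force with $|b|<F_c$ produces no velocity. For $\kappa=0$ the threshold cannot be improved, and the transition is explicit.

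\begin{theorem}\label{t.depin}
Let $\kappa=0$ and $b_t\equiv F\in\R$. Then, in probability,
\[
\frac{Y_t}{t}\to v(F)=\operatorname{sgn}(F)\Big(|F|-\frac{\beta^2}4\Big)_+ .
\]
If $|F|>\beta^2/4$, the family $(Y_t-v(F)t)/\sqrt t$ is tight as $t\to\infty$.
\end{theorem}

The coefficient of $u$ in \eqref{e.sde} is tied to $\kappa$. The next result shows that locking does not depend on such a tuning. Let $\sh(t,\cdot):\Z\to\Z$ be the single-step surface: its increments are $\pm1$, and each local maximum is lowered by $2$ at rate one. Initially $\sh(0,0)=0$, and the increments are independent and equal to $+1$ with probability $\varrho\in(0,1)$. The up-steps form the stationary TASEP of density $\varrho$. A \emph{slider} is a process $\sY_t\in\Z$, with $\sY_0=0$, that jumps only to neighboring sites of lower height. Its jump rates may be any bounded predictable processes, and it does not jump at the same times as the surface. Let $\sX_t$ be the second class particle started from the bond $(0,1)$.

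\begin{theorem}\label{t.slider}
Let $\delta>0$. Suppose that, whenever the slider has exactly one lower neighbor, it jumps there at rate at least $\varrho+\delta$ if this neighbor is on the left, and at least $1-\varrho+\delta$ if it is on the right. Then $\EE|\sY_t-\sX_t|\le C\sqrt t\log t$ for all large $t$, and
\[
\frac{\sY_t-(1-2\varrho)t}{2(\varrho(1-\varrho))^{1/3}\,t^{2/3}}\Rightarrow\mathfrak X .
\]
\end{theorem}

The rates in the two directions may be very different, and nothing is required at local maxima. For $\varrho=\frac12$, the theorem covers every slider whose downhill rates exceed a constant larger than $\frac12$.

\subsection{Motivation}
In \cite{GK23}, Gu and Komorowski computed the effective diffusivity of the polymer endpoint in a periodic environment. One of their aims was to see the superdiffusive exponent $2/3$ through the divergence of this diffusivity with the period; see also \cite{GK24}. Their key step is a time reversal, which turns the polymer into the passive scalar \eqref{e.sde} with $\kappa=1$ and $b=0$. This gives the joint law of the flow and of the gradient of the corrector. The link with the polymer is lost as soon as one changes $\kappa$ or adds a force. It is then natural to ask whether the anomalous transport belongs to the solvable point, or to the flow itself.

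Drossel and Kardar \cite{DK02} studied this question by renormalization arguments and simulations; see also \cite{Chi02,NBM05}. They predicted that particles advected with the flow follow the dynamics of the surface, with the exponent $2/3$. Theorems~\ref{t.lock} and \ref{t.slider} prove this for infinite-dimensional families of dynamics, and identify the limit law. By \eqref{e.limit}, the time-dependent diffusivity $\EE Y_t^2/t$ grows like $t^{1/3}$, with a prefactor that depends on neither $\kappa$ nor $b$. The response to a force is also unusual. The mobility vanishes on a whole interval of forces, and for $\kappa=0$ the fluid acts exactly as a dry friction of strength $\beta^2/4$.

Some cases remain open. We do not treat other coefficients of $u$ in \eqref{e.sde}, slower sliders, or particles that move against the flow. For $\kappa>0$, we do not know the true depinning threshold, only that it is at least $F_c$.

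\subsection{Context}
Sharp results on superdiffusion in this setting have concerned particles that are part of a solvable structure. The exponent $2/3$ is known for the second class particle of ASEP \cite{BS10} and for the two-point function of the stochastic Burgers equation \cite{BQS11}. For TASEP, the limit law and the limiting trajectory are known \cite{FS06,BFP14,RV21}, and shocks of the KPZ equation were analyzed in \cite{DS24}. The defect particle of Derrida and Evans \cite{DE99} has a phase where it moves at the characteristic speed, bounded by the same thresholds $\varrho$ and $1-\varrho$ as in Theorem~\ref{t.slider}. That particle acts on its environment and is solved by the Bethe ansatz.

A slider is a random walk in a conservative dynamic environment. For walks driven by exclusion processes, there are laws of large numbers, and central limit theorems in regimes where the walk escapes from the slow modes of the environment \cite{HS15,HKT20}. Anomalous fluctuations in the remaining regime were conjectured on numerical grounds \cite{AT12}. On the symmetric exclusion process, the speed is strictly monotone in the density \cite{CKR24}, in contrast with the locking found here. We are not aware of an earlier anomalous limit law for a passive walker with general rates in such an environment.

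Several ideas are borrowed. Controlling a tagged particle through a family of second class particles goes back to \cite{FKS91,BS10}. Our functional is suggested by the formula for the gradient of the corrector in \cite{GK23}, and by the jointly invariant measures of \cite{CGS24}. Lemma~\ref{l.gauss} is a dual form of the invariance of Brownian motion, proved by Gaussian integration by parts in the spirit of \cite{GQ24}. The formulation \eqref{e.weak} is a Zvonkin-type change of variable, as is common for singular diffusions \cite{DD16}. Tilting the initial slope, as we do in Section~\ref{s.limit}, is the method of \cite{BQS11}.

\subsection{Sketch of the argument and main challenges}
The usual approach to a passive scalar starts from the law of the environment seen from the particle. Here this law is unknown, and for a general $b$ there is no stationary regime at all. We avoid it by finding a quantity whose drift has a sign in \emph{every} configuration.

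Let $W$ be a two-sided Brownian motion with variance $\beta^2$ and drift $\theta>0$, independent of everything else. Consider
\begin{equation}\label{e.defr}
r_t=\frac{\int_{-\infty}^{Y_t}e^{W(y)}Z(t,y)\,dy}{\int_\R e^{W(y)}Z^-(t,y)\,dy},\qquad r_0=1 .
\end{equation}
The numerator is the mass on the left of the particle, and the denominator is the mass that started there. Both measures solve the SHE away from $Y_t$. Since $W$ is invariant for the dual dynamics, all bulk terms in the drift of $\E_Wr_t^\lambda$ cancel. What remains is the boundary term $bf-\frac{1-\kappa}2f'$ of \eqref{e.weak}, with $f=e^W$, and a thermal term which is negative for $0<\lambda<1$. After averaging over $W$, the derivative $f'$ acts as $(\theta+\frac12\beta^2+O(\lambda))f$. The It\^o correction $\frac12\beta^2$ survives as $\theta\to0$, and it is the origin of $F_c$. For $b<F_c$ and small $\lambda>0$, we obtain $\EE\,\E_Wr_t^\lambda\le1$.

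The second step is to read off the position of the particle. At a cost $e^{-C\log^2t}$, we can force $e^WZ$ to have a peak at $Y_t$. Then $r_t$ is essentially $(Z/Z^-)(t,Y_t)$, so this ratio cannot be very large. This confines $Y_t$ to the region where $\log Z^+$ and $\log Z^-$ differ by $O(\log^2t)$. That region has width $o(t^{2/3})$.

\subsection{Organization of the paper}
Section~\ref{s.super} proves the bound on $r_t$, and Section~\ref{s.confine} deduces the confinement. Theorems~\ref{t.lock} and \ref{t.depin} are proved in Section~\ref{s.limit}, and Theorem~\ref{t.slider} in Section~\ref{s.slider}. The appendices contain the construction of solutions and an integrability estimate.

\subsection{Notations}
(i) $\EE$ averages over the flow and the particle, and $\E_W$ over the auxiliary Brownian motion.

(ii) $q_t$ is the heat kernel and $\cZ_t(x,y)$ is the propagator of the SHE from $(0,y)$ to $(t,x)$. We fix an even probability density $\varphi\in C_c^\infty(-1,1)$, and set $\varphi_\eps=\eps^{-1}\varphi(\cdot/\eps)$.

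(iii) The change of variables $(t,x)\mapsto(\beta^4t,\beta^2x)$ reduces everything to $\beta=1$, which we assume from now on.

(iv) The reflection $x\mapsto-x$ maps a solution with force $b$ to a solution with force $-b$, and exchanges $Z^-$ and $Z^+$.

\section{A supermartingale for the passive scalar}\label{s.super}

In this section we bound a moment of the ratio \eqref{e.defr}, uniformly in time.

\subsection{Facts on the flow and the main estimate}
We use the following known results.

(F1) \cite{AJRS22} The ratio $\cZ_t(x,y)/q_t(x-y)$ is continuous and positive. For $t\le T$, this ratio and its inverse have uniformly bounded moments of all orders, and are a.s.\ bounded by a random constant times a polynomial in $|x|+|y|$. The kernel $\cZ_t$ is strictly totally positive. Consequently $\Pi(t,x):=(Z^+/Z)(t,x)$ increases strictly and continuously from $0$ to $1$ in $x$.

(F2) The process $h(t,\cdot)-h(t,0)$ is a two-sided Brownian motion \cite{BG97}, and $\operatorname{Var}h(t,0)\le Ct^{2/3}$ for $t\ge1$ \cite{BQS11}. By (F1) and the stationarity of the time increments, $\|h(t,0)\|_p\le C_pt$ for $t\ge1$ and $p<\infty$.

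(F3) The law of $\cZ_t$ is invariant under translations and under transposition. By the shear invariance of $\xi$, the solution $Z_\theta$ with initial data $e^{W_0(x)+\theta x}$ satisfies
\[
\{Z_\theta(t,x)\}_{x\in\R}\overset{\rm law}=\{e^{\theta x+\theta^2t/2}Z(t,x+\theta t)\}_{x\in\R}.
\]

(F4) \cite{QS23,Vir20} As $t\to\infty$, the process $(t/2)^{-1/3}\big(\log\cZ_t(0,2^{1/3}t^{2/3}y)+t/24\big)$ converges in law to $\mathcal A(y)-y^2$, locally uniformly in $y$.

\begin{proposition}\label{p.key}
Let $\theta>0$. Suppose that one of the following holds at all times:
\begin{itemize}
\item[(i)] $0<\lambda\le1$ and $b_t\le\frac{1-\kappa}2(\theta+\frac12-\lambda)$;
\item[(ii)] $\kappa=0$, $-1\le\lambda<0$ and $b_t\ge\frac12(\theta+\frac12-\lambda)$.
\end{itemize}
Then $\EE\,\E_Wr_t^\lambda\le1$ for all $t\ge0$.
\end{proposition}

Write $f=e^W$, $c=\theta+\frac12$, and
\[
\mu_1=Z(t,\cdot)1_{(-\infty,Y_t)},\qquad\mu_2=Z^-(t,\cdot).
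\]
For $\eps\in(0,1)$, let $m_i=\mu_i*\varphi_\eps$ and $f_\eps=f*\varphi_\eps$, and define
\[
A_i=\int fm_i=\int f_\eps\mu_i,\qquad\Phi=(A_1/A_2)^\lambda,\qquad\Phi_i=\partial\Phi/\partial A_i .
\]
We also set
\[
\Gamma_i(y)=A_i^{-1}\sup_{|z-y|\le1}f(z)\sup_{|z-y|\le1}\mu_i(z).
\]
All limits and integrations by parts below are justified by the next lemma, proved in Appendix~\ref{s.int}.

\begin{lemma}\label{l.dom}
There are $(\F_t)$-stopping times $\tau_n\uparrow\infty$ and $\gamma>0$ with the following property. On $\{\tau_n>0\}$, for $t\le\tau_n$ and $\eps\in(0,1)$, we have $|Y_t|\le n$ and
\[
\|\Phi\|_{L^8(\Pb_W)}\le C,\qquad\|\Gamma_i(y)\|_{L^8(\Pb_W)}\le Ce^{-\gamma|y|},
\]
where $C$ is deterministic and depends only on $n$ and $\theta$. Moreover, $\mu_i(y)\le Ce^{\theta|y|/8}$ for $y\le0$, and $\mu_i(y)\le Ce^{-y^{3/2}}$ for $y\ge0$.
\end{lemma}

\subsection{A Gaussian computation}
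Fix a time $t\le\tau_n$. Let
\[
\rho_i=\frac{fm_i}{A_i},\qquad\pi_i(y)=\int_y^\infty\rho_i,\qquad G_i(y)=\E_W[f(y)\Phi_i].
\]
Put $s_1=\lambda$ and $s_2=-\lambda$, so that $\Phi_i=s_i\Phi/A_i$. Define
\[
\sigma_k=\sum_js_j\pi_j^k,\qquad Q(a_1,a_2)=\Big(\sum_js_ja_j\Big)^2-\sum_js_ja_j^2 .
\]

\begin{lemma}\label{l.gauss}
We have
\begin{align}
G_i'(y)&=\E_W\big[f(y)\Phi_i\,(c+\sigma_1(y)-\pi_i(y))\big],\label{e.G1}\\
\sum_i\int G_i''m_i&=-\E_W\Big[\Phi\int Q(\rho_1,\rho_2)\Big].\label{e.G2}
\end{align}
\end{lemma}

\begin{proof}
Let $H$ be a functional of $f$, homogeneous of degree $-1$, and let $y_0<y$. By homogeneity we may normalize $f(y_0)=1$. The Cameron--Martin formula gives
\[
\E_W[f(y)H(f)]=e^{c(y-y_0)}\E_W[H(fe^{k_y})],\qquad k_y(z)=(z\wedge y-y_0)_+ .
\]
We differentiate in $y$, using $\partial_yk_y=1_{(y,\infty)}$, and undo the change of measure:
\begin{equation}\label{e.rule}
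\frac{d}{dy}\E_W[f(y)H]=\E_W[f(y)(cH+D_yH)],\qquad D_yH=\frac d{ds}H\big(fe^{s1_{(y,\infty)}}\big)\Big|_{s=0}.
\end{equation}
Since $D_yA_j=A_j\pi_j(y)$, taking $H=\Phi_i$ gives \eqref{e.G1}.

Next, we have $D_y\pi_j(y)=\pi_j(1-\pi_j)$ and $\pi_j'=-\rho_j$. A second application of \eqref{e.rule}, together with the explicit dependence on $y$, yields
\[
G_i''=\E_W\Big[f\Phi_i\Big(P_i-\sum_js_j\rho_j+\rho_i\Big)\Big],
\]
where
\[
P_i=(c+\sigma_1-\pi_i)^2+\sigma_1-\sigma_2-\pi_i(1-\pi_i).
\]
Multiply by $m_i$, use $fm_i\Phi_i=s_i\Phi\rho_i$, and sum over $i$. The last two terms give the right side of \eqref{e.G2}. The terms with $P_i$ form an exact derivative:
\[
\sum_is_i\rho_iP_i=-\frac d{dy}\Big[\tfrac13(c+\sigma_1)^3+\tfrac12\sigma_1^2-\big(c+\sigma_1+\tfrac12\big)\sigma_2+\tfrac23\sigma_3\Big].
\]
At $y=\pm\infty$ we have $\pi_1=\pi_2$, so every $\sigma_k$ vanishes there. Hence this derivative integrates to zero.
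\end{proof}

\subsection{Proof of Proposition~\ref{p.key}}
We add $W$ to the initial $\sigma$-field. By the bounds on $\mu_i$ in Lemma~\ref{l.dom}, a cutoff argument extends \eqref{e.weak}, and the weak form of the SHE for $Z^-$, to the test function $f_\eps$, up to time $\tau_n$. Let $\tilde\rho_i=f_\eps\mu_i/A_i$. By the It\^o formula, the drift of $\Phi$ is
\[
\begin{aligned}
\mathcal D_\eps={}&\frac12\sum_i\Phi_i\int fm_i''+\frac12\Phi\int Q(\tilde\rho_1,\tilde\rho_2)\\
&+\Phi_1Z(t,Y_t)\Big(b_tf_\eps-\frac{1-\kappa}2f_\eps'\Big)(Y_t)-\frac{\kappa\lambda(1-\lambda)}2\,\Phi\,\Big(\frac{f_\eps(Y_t)Z(t,Y_t)}{A_1}\Big)^2 .
\end{aligned}
\]
By Lemma~\ref{l.dom}, $\mathcal D_\eps$ is integrable, and the stopped martingale part is square integrable. Since $\Phi=1$ at time zero,
\begin{equation}\label{e.ito}
\EE\,\E_W\Phi(t\wedge\tau_n)=1+\EE\int_0^{t\wedge\tau_n}\E_W\mathcal D_\eps(s)\,ds .
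\end{equation}

We integrate by parts twice and apply \eqref{e.G2}. The first line of $\mathcal D_\eps$ then averages to
\[
\frac12\E_W\Big[\Phi\int\big(Q(\tilde\rho_1,\tilde\rho_2)-Q(\rho_1,\rho_2)\big)\Big].
\]
As $\eps\to0$, the functions $\rho_i$ and $\tilde\rho_i$ have the same limit almost everywhere, and they are bounded by $\Gamma_i$. So this expression tends to zero, and it is bounded uniformly in $\eps$.

The first term on the second line of $\mathcal D_\eps$ averages to
\[
Z(t,Y_t)\,\Big[\varphi_\eps*\Big(b_tG_1-\frac{1-\kappa}2G_1'\Big)\Big](Y_t).
\]
We use \eqref{e.G1}, and note that $\pi_1(y)\to0$ as $\eps\to0$, uniformly in $|y-Y_t|\le\eps$. It follows that $\E_W\mathcal D_\eps$ converges boundedly to
\begin{equation}\label{e.drift}
\lambda\,\E_W\Big[r_t^\lambda\,\eta\,\Big(b_t-\frac{1-\kappa}2\big(c-\lambda\bar\pi\big)-\frac{\kappa(1-\lambda)}2\,\eta\Big)\Big],
\end{equation}
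where
\[
\eta=\frac{f(Y_t)Z(t,Y_t)}{\int f\mu_1}\ge0,\qquad\bar\pi=\frac{\int_{Y_t}^\infty f\mu_2}{\int f\mu_2}\in[0,1].
\]
Under either (i) or (ii), the quantity \eqref{e.drift} is nonpositive. We let $\eps\to0$ and then $n\to\infty$ in \eqref{e.ito}, using Fatou's lemma on the left side. \qed

\section{Confinement near the interface}\label{s.confine}

We now turn Proposition~\ref{p.key} into a bound on the position of the particle. We work under the assumptions of Theorem~\ref{t.lock}, and fix $\lambda=(1-\alpha)/2$. Then condition (i) holds for every $\theta>0$, both for $b$ and for $-b$.

\subsection{A rough bound}

\begin{lemma}\label{l.rough}
For $p<\infty$ and $t\ge1$, we have $\|Y_t\|_p\le C_pt$.
\end{lemma}

\begin{proof}
Take $\theta=2$. The denominator $A$ of $r_t$ satisfies
\[
\EE\,\E_WA=\int_\R e^{2y+|y|/2}\int_{-\infty}^0q_t(y-z)e^{|z|/2}\,dz\,dy\le Ce^{Ct}.
\]
Let $x\ge1$. On $\{Y_t>x\}$, Jensen's inequality shows that the logarithm of the numerator is at least
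\[
\int_{x-1}^x\big(W(y)+h(t,y)\big)dy=2x-1+h(t,0)+N,
\]
where $N$ is a centered Gaussian of variance at most $2x$. So, on this event, one of $\log r_t$, $\log A$, $-h(t,0)$, $-N$ is at least $x/4$. By Proposition~\ref{p.key} and (F2), for $x\ge C't$ with $C'$ large, we get $\PP(Y_t>x)\le C_p(t/x)^p$ for every $p$. The lower tail follows by reflection.
\end{proof}

\subsection{Placing a peak at the particle}
Set
\[
L=\log t,\qquad K=C_1L^2,\qquad\ell=\lceil K^2\rceil,
\]
where $C_1$ is a large constant. Define $x_-<\cX_t<x_+$ by $\Pi(t,x_-)=e^{-K}$ and $\Pi(t,x_+)=1-e^{-K}$.

\begin{proposition}\label{p.confine}
If $C_1$ is large enough, then $\PP\big(Y_t\notin[x_--\ell,x_++\ell]\big)\le Ct^{-20}$ for all large $t$.
\end{proposition}

\begin{proof}
Let $\psi(y)=\log(Z/Z^-)(t,y)$. This function is nonnegative and increasing, and $\psi(x_+)=K$. By reflection, it suffices to bound the probability that $\psi(Y_t-\ell)>K$. We take $\theta=t^{-4}$.

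\emph{Step 1, a good event.} Let $\omega(z)=\sqrt{(1+|z|)\log(t+|z|)}$. Let $\mathcal G$ be the event that
\begin{itemize}
\item[(a)] $|Y_t|\le t^2$ and $|h(t,0)|\le t^2$;
\item[(b)] $|h(t,y+z)-h(t,y)|\le M\omega(z)$ for all $|y|\le t^2$ and $z\in\R$;
\item[(c)] $\int_{t^3/2}^\infty e^yZ^-(t,y)\,dy\le e^{-t^3}$.
\end{itemize}
We fix $M\ge1$ so large that $\PP(\mathcal G^c)\le Ct^{-20}$. For (a) this follows from Lemma~\ref{l.rough} and (F2), and for (b) from a union bound for Brownian motion. The integral in (c) has mean at most $e^{-t^5/C}$.

\emph{Step 2, an event for $W$.} Condition on $\F_t$, and define
\begin{equation}\label{e.Xi}
\Xi(z)=9M\sqrt L\,\Big(\sqrt{L^2+|z|\wedge t^{10}}-L\Big).
\end{equation}
We have $|\Xi'|\le CL^{-1/2}$ and $\int|\Xi'|^2\le CL^2$. Let $E$ be the event that
\[
|W(Y_t+z)-W(Y_t)-\theta z+\Xi(z)|\le M\omega(z)\quad\text{for all }z\in\R .
\]
If we add the drift $-\Xi'(\cdot-Y_t)$ to $W$, then $E$ has probability at least $\frac12$. The density of this change of measure has second moment $\exp\int|\Xi'|^2$. By the Cauchy--Schwarz inequality,
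\begin{equation}\label{e.cost}
\Pb_W(E)\ge\tfrac14e^{-CL^2}.
\end{equation}

\emph{Step 3, the ratio is large.} Let $g(z)$ be the increment of $W+h(t,\cdot)$ from $Y_t$ to $Y_t+z$. On $\mathcal G\cap E$ we have $|g(z)-\theta z+\Xi(z)|\le2M\omega(z)$. Since $\omega(z)\le4\sqrt{L(1+|z|)}$ for $|z|\le t^{10}$, it follows that
\begin{equation}\label{e.g}
\begin{aligned}
g(z)&\ge-C\sqrt L&&\text{for }-1\le z\le0,\\
g(z)&\le CL^{3/2}-\sqrt{|z|}&&\text{for }-t^{10}\le z\le t^3,\\
g(z)&\le-\theta|z|/2&&\text{for }z<-t^{10}.
\end{aligned}
\end{equation}
We write
\[
r_t=\frac{\int_{-\infty}^0e^{g(z)}\,dz}{\int_\R e^{g(z)-\psi(Y_t+z)}\,dz}.
\]
The numerator is at least $e^{-C\sqrt L}$. In the denominator, the region $z<-t^{10}$ contributes at most $e^{-t}$. So does the region $z>t^3$: there $W(Y_t+z)-W(Y_t)\le Y_t+z$, and we can use (c) together with $Z(t,Y_t)\ge e^{-2t^2}$.

Suppose now that $\psi(Y_t-\ell)>K$. Then $\psi(Y_t+z)>K$ for all $z\ge-\ell$, and the remaining region contributes at most
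\[
e^{CL^{3/2}}\Big(Ce^{-K}+\int_\ell^\infty e^{-\sqrt z}\,dz\Big).
\]
Hence $r_t\ge e^{K/2}$ for large $t$.

\emph{Step 4, conclusion.} By \eqref{e.cost} and Proposition~\ref{p.key},
\[
1\ge\EE\,\E_Wr_t^\lambda\ge\tfrac14e^{\lambda K/2-CL^2}\,\PP\big(\mathcal G\cap\{\psi(Y_t-\ell)>K\}\big).
\]
The constant $C$ does not depend on $C_1$, so the claim follows for $C_1$ large.
\end{proof}

\section{Scaling limit and depinning}\label{s.limit}

It remains to study the points $x_\pm$ and $\cX_t$, which no longer involve the particle.

\subsection{Width and law of the interface}

\begin{lemma}\label{l.width}
For all large $t$,
\[
\EE(x_+-x_-)\le\sqrt{8Kt},\qquad\PP(|x_\pm|>x)\le Ct^2x^{-3}\quad\text{for }x\ge t^{2/3}.
\]
Moreover, $\cX_t/(2^{1/3}t^{2/3})\Rightarrow\mathfrak X$.
\end{lemma}

\begin{proof}
Consider the endpoint distribution of the polymer started at $(t,0)$,
\[
\nu(dy)=Z(t,0)^{-1}\cZ_t(0,y)e^{W_0(y)}\,dy .
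\]
Let $z_-<z_0<z_+$ be its quantiles of orders $e^{-K}$, $\frac12$ and $1-e^{-K}$. By translation invariance, $\Pi(t,x)$ has the law of $\nu((-x,\infty))$ for each $x$. Therefore $x_\pm$ has the law of $-z_\mp$, and $\cX_t$ has the law of $-z_0$.

Let
\[
\Lambda(s)=\log\int e^{sy}\nu(dy)=\log Z_s(t,0)-h(t,0).
\]
By (F2) and (F3), $\Lambda(s)$ has mean $s^2t/2$ and variance at most $C(t^{2/3}+|s|t)$. For $s>0$, we have
\begin{equation}\label{e.leg}
sz_+\le\Lambda(s)+K,\qquad-sz_-\le\Lambda(-s)+K .
\end{equation}
Take $s=x/t$ with $x\ge t^{2/3}$. If $z_+>x$, then $\Lambda(s)-s^2t/2\ge x^2/(4t)$. By Chebyshev's inequality, this has probability at most $Ct^2x^{-3}$. The same bound holds for the event $z_-<-x$, which proves the tail estimate. Adding the two inequalities in \eqref{e.leg} gives $\EE(z_+-z_-)\le st+2K/s$, and we choose $s=\sqrt{2K/t}$.

Finally, measure $y$ in units of $2^{1/3}t^{2/3}$. The density of $\nu$ is then proportional to $\exp((t/2)^{1/3}\mathcal H_t(y))$, where, by (F4), $\mathcal H_t$ converges in law to $\mathcal A(y)-y^2+\sqrt2\mathcal B(y)$, locally uniformly. The limit has a unique maximizer on each interval $[-A,A]$ and on $\R$. With probability at least $1-CA^{-3}$, the measure $\nu$ gives mass at most $2e^{-K}$ to the complement of $[-A,A]$. By the Laplace principle on $[-A,A]$, followed by $A\to\infty$, the rescaled median converges in law to $\mathfrak X$. The law of $\mathfrak X$ is symmetric, so the proof is complete.
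\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.lock}]
Outside the exceptional event of Proposition~\ref{p.confine}, we have
\[
|Y_t-\cX_t|\le x_+-x_-+\ell,\qquad|Y_t|\le|x_-|+|x_+|+\ell .
\]
On that event, $Y_t^2$ and $|\cX_t|$ contribute $o(1)$ in expectation, by the Cauchy--Schwarz inequality and Lemmas~\ref{l.rough} and \ref{l.width}. Thus Lemma~\ref{l.width} gives \eqref{e.lock}, and hence the limit law. Its tail bound shows that $Y_t^2/t^{4/3}$ is uniformly integrable, which gives the convergence of the second moment.
\end{proof}

\subsection{The depinning transition}

\begin{proof}[Proof of Theorem~\ref{t.depin}]
Let $r_t(x)$ be the ratio \eqref{e.defr} with $Y_t$ replaced by a deterministic $x$. It is increasing in $x$. We claim that, under $\PP\otimes\Pb_W$,
\begin{equation}\label{e.rx}
\log r_t(x)=\theta\Big(x-\frac{\theta t}2\Big)+O_P(\sqrt t),
\end{equation}
uniformly for $|x|\le Ct$ and for $\theta$ in a compact subset of $(0,\infty)$.

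Let $\zeta=\log\int_{-\infty}^0e^{\theta z+\sqrt2\mathcal B(z)}dz$, which is finite. By (F2), the logarithm of the numerator is $W(x)+h(t,x)$ plus a copy of $\zeta$. It therefore equals $\theta x+\EE h(t,0)+O_P(\sqrt t)$. By transposition, the denominator is $\int_{-\infty}^0e^{W_0(y)}\tilde Z(y)\,dy$, where $\tilde Z$ has the law of $Z_\theta(t,\cdot)$ and is independent of $W_0$. Its logarithm is $\log\tilde Z(0)$ plus a copy of $\zeta$. By (F3), this equals $\theta^2t/2+\EE h(t,0)+O_P(\sqrt t)$. This proves \eqref{e.rx}.

Suppose that $F>\frac14$, and let $\theta_0=2F-\frac12$, so that $v(F)=\theta_0/2$. Apply Proposition~\ref{p.key}(i) with $\lambda=t^{-1/2}$ and $\theta=\theta_0+\lambda$. It shows that $\log r_t>A\sqrt t$ has probability at most $e^{-A}$. On the event $\{Y_t>x\}$, with $x=v(F)t+A'\sqrt t$, we have by \eqref{e.rx}
\[
\log r_t\ge\log r_t(x)=\theta\big(A'-\tfrac12\big)\sqrt t+O_P(\sqrt t).
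\]
Hence $\limsup_t\PP(Y_t>v(F)t+A'\sqrt t)\to0$ as $A'\to\infty$. The lower bound follows in the same way from Proposition~\ref{p.key}(ii), with $\lambda=-t^{-1/2}$ and $\theta=\theta_0+\lambda$. The case $F<-\frac14$ follows by reflection.

If $|F|\le\frac14$, then condition (i) holds for every $\theta=\lambda\in(0,1)$. The same argument gives $Y_t\le\theta t/2+O_P(\sqrt t)$. Using reflection and letting $\theta\to0$, we conclude that $Y_t/t\to0$.
\end{proof}

\section{Sliders on the single-step surface}\label{s.slider}

The proof of Theorem~\ref{t.slider} follows the same plan, with integrals replaced by maxima.

\subsection{The supermartingale}
Call a function $\Z\to\Z$ with increments $\pm1$ a \emph{profile}. When the clock at $x$ rings, a profile $g$ is replaced by $T_xg$, which differs from $g$ only at $x$:
\[
T_xg(x)=\max(g(x-1),g(x+1))-1 .
\]
For two profiles, let $\la g,f\ra=\sup_y(g+f)(y)$. Since $f(x)-1\le f(x\pm1)$, we have the duality
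\begin{equation}\label{e.dual}
\la T_xg,f\ra=\sup_{y\ne x}(g+f)(y)=\la g,T_xf\ra .
\end{equation}
Let $g^{(y)}$ agree with $g$ on $(-\infty,y]$ and have slope $-1$ on $[y,\infty)$. Then $\la g^{(y)},f\ra=\sup_{z\le y}(g+f)(z)$.

Let $\sh^-$ be the evolution of $\sh(0,\cdot)^{(0)}$ under the same clocks as $\sh$. Similarly, let $\sh^+$ start from the profile that agrees with $\sh(0,\cdot)$ on $[0,\infty)$ and has slope $+1$ on $(-\infty,0]$. Since $T_x$ commutes with maxima, $\sh=\max(\sh^-,\sh^+)$. Since TASEP is attractive, $\sh^+-\sh^-$ is nondecreasing in space.

\begin{proposition}\label{p.lattice}
Let $f$ be an independent two-sided random walk whose steps equal $+1$ with probability $p\in(1-\varrho,1)$, and $-1$ otherwise. Let $e^{4\lambda}=1+\delta$. Then
\[
\Phi_t=\exp\Big(\lambda\la\sh(t)^{(\sY_t)},f\ra-\lambda\la\sh^-(t),f\ra\Big)
\]
satisfies $\EE\,\E_f\Phi_t\le1$.
\end{proposition}

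\begin{proof}
The function $\sh+f$ tends to $-\infty$ on the left, locally uniformly in time. The two profiles in $\Phi_t$ agree far on the left and have slope $-1$ far on the right. So both suprema are attained, and $\Phi_t$ is a bounded function of the increments of $f$. A clock changes a supremum only if it rings at the unique maximizer. Thus, given $f$, the process $\log\Phi_t$ has bounded jumps and a bounded jump rate. Since $\Phi_0=1$, it suffices to show that its drift is nonpositive after averaging over $f$.

Write $y=\sY_t$, $g_1=\sh^{(y)}$, $g_2=\sh^-$, and $\Phi=\Phi(g_1,g_2;f)$. Let $\zeta_x=1\{f(x)>f(x-1)\}$. A local maximum and a local minimum of $f$ at $x$ have the same probability. So, by \eqref{e.dual},
\[
\E_f[\Phi(T_xg_1,T_xg_2;f)-\Phi]=\E_f[\Phi(g_1,g_2;T_xf)-\Phi]=\E_f[\Phi\cdot(\zeta_{x+1}-\zeta_x)].
\]
The sum over $x$ telescopes. It vanishes because $\E_f[\Phi\zeta_x]\to p\,\E_f\Phi$ as $|x|\to\infty$.

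In the true dynamics, $g_1$ is replaced by $(T_x\sh)^{(y)}$ rather than by $T_xg_1$. These two profiles coincide for $x\ne y$. The averaged drift is therefore equal to
\begin{equation}\label{e.defect}
\E_f\big[\Phi((T_y\sh)^{(y)},T_yg_2;f)-\Phi(T_yg_1,T_yg_2;f)\big]
\end{equation}
plus the contribution of the jumps of the slider. A jump to the right is downhill, so it does not change $g_1$. A jump to the left can only decrease $\Phi$.

If $\sh(y-1)>\sh(y)$, then \eqref{e.defect} vanishes. If $y$ is a local maximum, then $(T_y\sh)^{(y)}\le T_yg_1$, and \eqref{e.defect} is nonpositive. The remaining case is $\sh(y-1)<\sh(y)<\sh(y+1)$. Here $(T_y\sh)^{(y)}=g_1$, and the slider jumps to the left at some rate $l\ge\varrho+\delta$.

Let $R$ be the event that $(\sh+f)(y)>(\sh+f)(z)$ for all $z<y$. The jump of the slider lowers $\la g_1,f\ra$ by $2\cdot1_R$, while $T_y$ lowers it by $2\cdot1_R(1-\zeta_{y+1})$. Also $\Phi(g_1,T_yg_2;f)\le e^{2\lambda}\Phi$. So the averaged drift is at most
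\[
(1-e^{-2\lambda})\,\E_f\Big[\Phi1_R\big(e^{2\lambda}(1-\zeta_{y+1})-l\big)\Big].
\]
Changing the step $\zeta_{y+1}$ does not affect $R$, and changes $\Phi$ by a factor of at most $e^{2\lambda}$. Hence
\[
\E_f[\Phi1_R(1-\zeta_{y+1})]\le(1-p)e^{2\lambda}\,\E_f[\Phi1_R].
\]
Since $(1-p)e^{4\lambda}\le\varrho(1+\delta)\le l$, the drift is nonpositive.
\end{proof}

\subsection{Proof of Theorem~\ref{t.slider}}
We keep the parameters $L,K,\ell,\theta,\Xi$ of Section~\ref{s.confine}. Let $I_t$ be the interval of those $x\in\Z$ for which $|\sh^+-\sh^-|(t,x)\le K$.

\emph{Step 1, confinement.} We repeat the proof of Proposition~\ref{p.confine}, with $\psi=(\sh-\sh^-)(t,\cdot)=(\sh^+-\sh^-)_+(t,\cdot)$ and $p=1-\varrho+\theta/2$. The mean slope of $\sh+f$ is then $\theta$.

The good event now requires three things: $|\sY_t|\le t^2$; the bound (b) for $\sh(t,y)-(2\varrho-1)y$; and that $\sh^-(t,\cdot)$ has slope $-1$ on $[t^2,\infty)$. By Poisson tail bounds and Hoeffding's inequality, it fails with probability at most $Ct^{-20}$.

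To obtain \eqref{e.cost}, we lower the mean of each increment $f(\sY_t+z)-f(\sY_t+z-1)$ by $\Xi(z)-\Xi(z-1)$. This is possible because $|\Xi'|\le CL^{-1/2}$. The density of the new product measure has second moment at most $\exp(C\int|\Xi'|^2)$.

The upper bounds in \eqref{e.g} then hold for the increments $g$ of $\sh+f$. The sites $z>t^3$ play no role, since $\sh^-+f$ is nonincreasing on $[t^2,\infty)$. If $\psi(\sY_t-\ell)>K$, we get
\[
\lambda^{-1}\log\Phi_t\ge-\sup_{z\le t^3}\big(g(z)-\psi(\sY_t+z)\big)\ge K/2 .
\]
We apply Proposition~\ref{p.lattice}, and its reflected version, in which $\varrho$ becomes $1-\varrho$. This shows that $\operatorname{dist}(\sY_t,I_t)\le\ell$ with probability at least $1-Ct^{-20}$.

\emph{Step 2, the width.} Write $\sh_0=\sh(0,\cdot)$. Let $w^x$ be obtained from the wedge $-|\cdot-x|$ by applying the clocks of $[0,t]$ in reverse order. By \eqref{e.dual},
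\begin{equation}\label{e.var}
\sh^\pm(t,x)=\sup_{\pm y\ge0}(\sh_0+w^x)(y).
\end{equation}
Let $z_-\le z_+$ be the extreme points of the set where $\sh_0+w^0\ge\la\sh_0,w^0\ra-K$. By translation invariance, $\PP(x\in I_t)=\PP(z_-\le-x\le z_+)$. Hence $\EE|I_t|=\EE(z_+-z_-)+1$. By the finite speed of propagation, $z_\pm/t$ have uniform exponential tails, so
\[
\EE|\sh_0(z_\pm)-(2\varrho-1)z_\pm|\le C\sqrt t .
\]

For small $s>0$, let $\sh_0^s$ be obtained from $\sh_0$ by turning each down-step into an up-step, independently with probability $s/(1-\varrho)$, keeping $\sh_0^s(0)=0$. It is a stationary profile of density $\varrho+s$. Therefore
\[
\EE\la\sh_0^s,w^0\ra=-2(\varrho+s)(1-\varrho-s)t .
\]
On the other hand,
\[
\la\sh_0^s,w^0\ra\ge\la\sh_0,w^0\ra-K+(\sh_0^s-\sh_0)(z_+).
\]
Given $\sh_0$ and $w^0$, the last term has mean $\frac s{1-\varrho}(z_+-\sh_0(z_+))$. So its expectation is $2s\EE z_++O(s\sqrt t)$. We argue in the same way with the density $\varrho-s$ and the point $z_-$, and add the two inequalities:
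\[
4s^2t\ge2s\,\EE(z_+-z_-)-2K-Cs\sqrt t .
\]
Taking $s=\sqrt{K/t}$ gives $\EE|I_t|\le C\sqrt t\log t$.

\emph{Step 3, conclusion.} Consider the two initial profiles obtained from $\sh_0$ by making the bond $(0,1)$ an up-step or a down-step, without changing $\sh_0$ on $(-\infty,0]$. The second class particle $\sX_t$ is the first site where their evolutions differ. By the duality used in \eqref{e.var}, they differ at $x$ if $(\sh^+-\sh^-)(t,x)>4$, and they agree at $x$ if $(\sh^+-\sh^-)(t,x)<-4$. Hence $\operatorname{dist}(\sX_t,I_t)\le1$. Since $\|\sX_t\|_2+\|\sY_t\|_2\le Ct$, Steps 1 and 2 give $\EE|\sY_t-\sX_t|\le C\sqrt t\log t$.

Finally, the law of $\sX_t$ is the normalized two-point function of the stationary TASEP. It is known that $(\sX_t-(1-2\varrho)t)/(2(\varrho(1-\varrho))^{1/3}t^{2/3})$ converges in law to $\mathfrak X$ \cite{FS06,BFP14,Pim22}. \qed

\appendix

\section{Singular diffusion: existence of solutions}\label{s.exist}

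Let $Z^\eps$ solve the SHE with noise $\xi^\eps=\xi*\varphi_\eps$, mollified in space, and with initial data $e^{W_0*\varphi_\eps}$. Then $Z^\eps\to Z$ locally uniformly, in probability \cite{BC95}. Let $Y^\eps$ solve \eqref{e.sde} with $u^\eps=\nabla\log Z^\eps$ and with a force satisfying $|b^\eps|\le\bar b$.

\begin{proposition}\label{p.exist}
Suppose that $\kappa<1$ or $\bar b=0$. Then $(W_0,\xi,B,\int_0^\cdot b^\eps,Y^\eps)$ is tight as $\eps\to0$, and every limit point is a solution in the sense of \eqref{e.weak}, with $|b|\le\bar b$. If $b^\eps\equiv F$, then $b\equiv F$.
\end{proposition}

\begin{proof}
Apply the It\^o--Wentzell formula to $\int_{-\infty}^xfZ^\eps$ at $x=Y_t^\eps$. There is no cross variation, because $B$ and $\xi$ are independent. The boundary terms in the drift are
\[
\tfrac12\big(f\nabla Z^\eps-f'Z^\eps\big)+\tfrac\kappa2\big(f\nabla Z^\eps+f'Z^\eps\big)+b^\eps fZ^\eps-\tfrac{1+\kappa}2f\nabla Z^\eps .
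\]
The terms with $\nabla Z^\eps$ cancel, so \eqref{e.weak} holds for $(Z^\eps,\xi^\eps,b^\eps,Y^\eps)$.

Choose $\theta\ge1$ with $\bar b\le(1-\kappa)\theta/2$, and take $f(y)=e^{\theta y}$. Then
\[
e^{-\theta^2t/2}\int_{-\infty}^{Y_t^\eps}e^{\theta y}Z^\eps(t,y)\,dy
\]
is a nonnegative local supermartingale, with initial mean bounded uniformly in $\eps$. By (F1), $\inf_{t\le T}\int_{n-1}^ne^{\theta y}Z(t,y)\,dy\to\infty$ as $n\to\infty$, and the same holds for each $Z^\eps$. Together with reflection, this excludes explosion and shows that $\sup_{t\le T}|Y_t^\eps|$ is tight.

Next, take $f\in C_c^\infty$ equal to $1$ on $[-n,n]$, and let $N_t^\eps=\int_{-\infty}^{Y_t^\eps}fZ^\eps$. The drift of $N^\eps$ and the rate of its quadratic variation are bounded in terms of the supremum of $Z^\eps$ on a compact set. So $N^\eps$ is tight. As long as $|Y^\eps|\le n$, we have
\[
|Y_t^\eps-Y_s^\eps|\inf_{[-n,n]}Z^\eps(t,\cdot)\le|N_t^\eps-N_s^\eps|+\int|f|\,|Z^\eps(t,\cdot)-Z^\eps(s,\cdot)| .
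\]
Thus $Y^\eps$ is tight. The processes $\int_0^\cdot b^\eps$ are uniformly Lipschitz. Along a convergent subsequence, each term of \eqref{e.weak} passes to the limit; for the stochastic integrals this is the convergence theorem of \cite{KP96}.
\end{proof}

\section{Integrability: proof of Lemma~\ref{l.dom}}\label{s.int}

Let $a=\min(1,\theta/16)$ and $\gamma=a\theta/8$. Let $\tau_n$ be the first time at which one of
\[
|Y_t|,\qquad\sup_y\big(|h(t,y)|-\gamma|y|\big),\qquad\sup_{\pm y\ge1}e^{|y|^{3/2}}Z^\mp(t,y)
\]
reaches $n$. By (F1) and the sublinear growth of $W_0$, we have $\tau_n\uparrow\infty$. On $\{\tau_n>0\}$ and for $t\le\tau_n$, there are deterministic constants $C$ and $y_*<-n$ such that
\[
\begin{aligned}
&C^{-1}e^{-\gamma|y|}\le\mu_i(y)\le Ce^{\gamma|y|}&&\text{for }y\le y_*,\\
&|\mu_1-\mu_2|(y)+(\mu_1+\mu_2)(y)1_{y\ge y_*}\le Ce^{-|y|^{3/2}}&&\text{for all }y .
\end{aligned}
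\]
This gives the stated bounds on $\mu_i$. It also gives, for every $y\le y_*-2$,
\begin{equation}\label{e.lower}
A_i\ge C^{-1}e^{-\gamma|y|}\inf_{|z-y|\le2}f(z).
\end{equation}

Taking $y=y_*-2$ shows that $1/A_i$ has bounded moments of all orders under $\Pb_W$. So does $A_1-A_2$, by the decay of $\mu_1-\mu_2$. Hence so do $A_1/A_2=1+(A_1-A_2)/A_2$ and its inverse, which proves the bound on $\Phi$. The bound on $\Gamma_i(y)$ for $y\ge y_*-2$ follows in the same way from the decay of $\mu_i$.

For $y<y_*-2$, we take the geometric mean of \eqref{e.lower} at $y$ and at $y_*-2$, with weights $1-a$ and $a$. This gives
\[
\Gamma_i(y)\le Ce^{2\gamma|y|}\,e^{a(W(y)-W(y_*-2))}\,e^{2O},
\]
where $O$ is the sum of the oscillations of $W$ on the intervals of radius $2$ around $y$ and $y_*-2$. All exponential moments of $O$ are bounded uniformly in $y$. By H\"older's inequality,
\[
\|\Gamma_i(y)\|_{L^8(\Pb_W)}\le C\exp\big((2\gamma-a\theta+8a^2)|y|\big)\le Ce^{-2\gamma|y|}.\qquad\qed
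\]

\end{document}
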